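\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\qE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1 (#2).}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title[Compressibility arrests superdiffusion]{A Critical Drift-Diffusion Equation: Compressibility Arrests Superdiffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study planar Brownian motion whose drift is the curl of a Gaussian free field, of small amplitude $\eps$, plus the gradient of an independent one, of amplitude $\delta$. For $\delta=0$ the mean-square displacement is known to grow like $t\sqrt{\ln t}$. We prove that this behavior is unstable. For every $\delta>0$, however small, and up to any fixed multiple of $\eps$, a quenched invariance principle holds on the ordinary diffusive scale, with diffusivity close to $\eps^2/\delta^2$. We also determine the effective diffusivity on every length scale. This confirms a renormalization picture proposed by physicists in 1985. The proof is a scale-by-scale homogenization that uses neither an invariant measure nor an energy estimate.
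\end{abstract}

\maketitle

\subsection{The drift-diffusion process $X$ for a Gaussian ensemble of compressible drifts $b$}

We consider, in the plane, the process
\[
dX=b(X_t)\,dt+\sqrt2\,dW,\qquad\text{with generator}\quad \LL=\Delta+b\cdot\nabla .
\]
Let $P_\parallel(k)=k\otimes k/|k|^2$ and $P_\perp=\id-P_\parallel$. Let $\omega_\perp$ and $\omega_\parallel$ be independent centered stationary Gaussian vector fields with spectral densities $P_\perp$ and $P_\parallel$ (white noise having density $\id$). They are the curl and the gradient of two independent Gaussian free fields. Write $\D_r(y)$ for the open disc of radius $r$ about $y$, and $\D_r=\D_r(0)$. Fix a smooth radial probability density $\chi$ supported in $\D_{1/2}$, and set
\begin{equation}\label{drift}
b=\sqrt{2\pi}\,\chi*(\eps\,\omega_\perp+\delta\,\omega_\parallel).
\end{equation}
We write $\PP,\E$ for the law of $b$, and $\qE_x$ for the expectation over $W$ alone when $X_0=x$.

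For $\delta=0$ this is diffusion in the curl of the Gaussian free field, and $\eps$ is the P\'eclet number. On scale $L$ the effective diffusivity is then about $\sqrt{1+\eps^2\ln L}$, so that $X$ is superdiffusive. After the bounds of T\'oth and Valk\'o \cite{TV} and of Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{CHT}, the sharp order was found by Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW}. Armstrong, Bou-Rabee and Kuusi \cite{ABK24} proved a quenched superdiffusive invariance principle. Morfe, Otto and Wagner \cite{MOW} showed that the Jacobian of the Lagrangian coordinates is approximated by a geometric Brownian motion on $\mathbf{SL}(2)$; see also \cite{KOW}. All these works rely on $\nabla\cdot b=0$. We ask what remains if this constraint is violated ever so slightly.

\subsection{Normal diffusion, and the crossover to it}

\begin{theorem}\label{thm1}
For every $\kappa\ge1$ there are $\eps_0,a>0$ such that the following holds whenever
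\begin{equation}\label{regime}
0<\eps\le\eps_0\qquad\text{and}\qquad 0<\delta\le\kappa\eps .
\end{equation}
There is a deterministic $\lambda_\infty$ with
\[
\Big|\frac{\delta^2}{\eps^2}\,\lambda_\infty-1\Big|\le\eps^a
\]
such that, for almost every $b$, the process $(L^{-1}X_{L^2t})_{t\ge0}$ started at the origin converges in law to $\sqrt{2\lambda_\infty}\,W$ as $L\uparrow\infty$, and $\qE_0|X_t|^2/t\to4\lambda_\infty$ as $t\uparrow\infty$.
\end{theorem}

The threshold $\eps_0$ does not depend on $\delta$. At a fixed small P\'eclet number, every compressible component in \eqref{drift}, no matter how weak, thus puts an end to superdiffusion. The second result describes how this happens. Define $m(L)$ and $\lambda(L)$ by
\begin{equation}\label{ode}
\frac{dm}{d\ln L}=-\frac{m^2}2\big(\delta^2+(\eps^2-\delta^2)m\big),\quad m(1)=1,\qquad
\lambda=\frac{\eps^2}{\delta^2+(\eps^2-\delta^2)m}.
\end{equation}

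\begin{theorem}\label{thm2}
In the regime \eqref{regime}, the exit time $\tau_L$ from $\D_L$ satisfies
\[
\PP\Big(\Big|\frac{4\lambda(L)}{L^2}\,\qE_0\tau_L-1\Big|>\eps^a\Big)\le\eps^a
\qquad\text{for all }L\ge1 .
\]
\end{theorem}

For $\delta\ll\eps$, \eqref{ode} gives $\lambda^2\approx1+\eps^2\ln L$ as long as $\ln L\ll\eps^2/\delta^4$, and $\lambda\approx\eps^2/\delta^2$ once $\ln L\gg\eps^2/\delta^4$. The picture of \cite{MOW} suggests why. The Jacobian $F$ has second moment of order $\lambda$. A weak compressible drift acts on the Lagrangian coordinates through $F$, which amplifies its variance from $\delta^2$ to $\delta^2\lambda$. It catches up with the divergence-free drift when $\delta^2\lambda=\eps^2$. This explanation is heuristic and is not used in the proof.

\medskip

The ensemble \eqref{drift} is the one of Fisher, Friedan, Qiu, Shenker and Shenker \cite{FFQSS}; see also \cite{AN,KLY} and the review \cite{BG}. The one-loop renormalization equations that we justify in Section \ref{S:flow}, and the resulting prediction of normal diffusion, are due to this physics literature. The rigorous results on critical long-range drifts that we know of concern the two boundary cases. These are $\delta=0$, discussed above, and the potential case $\eps=0$, for which see \cite{BDG,ABK26}. Both have an explicit invariant measure and can be written in divergence form. Neither structure is available when $\eps\delta\ne0$.

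The closest work without such structure is that of Bricmont and Kupiainen \cite{BK}, Sznitman and Zeitouni \cite{SZ}, Bolthausen and Zeitouni \cite{BZ}, and Baur and Bolthausen \cite{BB}. It treats weak drifts with finite range of dependence in dimensions three and higher, where the disorder contracts from scale to scale. In the plane it does not contract; see \cite[Section 0.5]{Baur}. Our ensemble has finite range only for $\delta=\eps$. Otherwise its correlations decay like $|x|^{-2}$, and the diffusivity changes by the unbounded factor $\eps^2/\delta^2$.

We do not treat large P\'eclet numbers, and our estimates are not uniform as $\delta/\eps\uparrow\infty$. As in \cite{ABK24}, the ultra-violet cut-off is a mollification and not the sharp Fourier cut-off of \cite{MOW}.

\subsection{Strategy of proof}

As in \cite{CMOW,ABK24,MOW} we homogenize scale by scale. On the scale $L_n=\ell^n$ we construct a local random operator $B_n$ and a random distribution $\rho_n$ such that, for constants $s$,
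\begin{equation}\label{eff}
-\LL u=s\ \text{ in }\D_{6L_n}(y)\quad\Longrightarrow\quad-\Delta u=B_nu+s\rho_n\ \text{ in }\D_{L_n}(y).
\end{equation}
This identity is exact. Four observations make it useful.

First, $B_{n+1}$ is essentially $B_n\U$, where $\U$ is any operator that reproduces solutions. Where $B_n$ is small we take for $\U$ a truncated Neumann series, and elsewhere the $\LL$-harmonic extension. The latter is controlled by the maximum principle. As in \cite{SZ,BZ}, one exceptional region is treated differently from several.

Second, this recursion transports the functional $B_n^*1$, which measures compressibility, exactly. Errors in the compressible part are therefore proportional to that part. This is what makes the result uniform as $\delta\downarrow0$.

Third, averaging contracts $B_n$ up to two covariance parameters. Their flow is computed by comparison with a Gaussian field.

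Fourth, traps are controlled by moments of the Harnack constant. These improve from scale to scale because the Harnack constant of a disc is bounded by that of any circle around it.

\medskip

\noindent\textit{Conventions.} A universal $\alpha\in(0,1)$ is fixed in Lemma \ref{L:osc}. We then fix, in this order, a multiple $p$ of $16$ with $p\ge\max\{256,8/\alpha\}$, a large integer $\ell$, a small threshold $\theta$, and $\eps_0$. Constants in $\lesssim$ depend only on $\chi,\kappa,p$. The constants $C_\ell$ may also depend on $\ell$, and those in $C$ and $O(\cdot)$ on $\ell$ and $\theta$. None depends on $n,\eps,\delta$. The exponent $a>0$ may decrease from one statement to the next. We write $\|\cdot\|_q$ for the norm of $L^q(\PP)$.

\section{Local operators}

\subsection{Mixing properties of the ensemble}

A random variable is \emph{local to} $U$ if it depends only on the restrictions of $\omega_\perp,\omega_\parallel$ to $U$. A random object is \emph{covariant} if its dependence on $(\omega_\perp,\omega_\parallel)$ commutes with all Euclidean motions. If $U$ is a disc or an annulus, $U^+$ is obtained by doubling the outer and halving the inner radius. The following lemma is proved in Appendix \ref{A}.

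\begin{lemma}\label{L:gauss}
(i) Let $F_i\ge0$ be local to discs or annuli $U_i$, and let no point lie in more than $N$ of the $U_i^+$. Then $\E\prod_iF_i\le\prod_i\|F_i\|_{q}$ for some $q\lesssim N$. There is a universal $R_0$ such that $\E F_1F_2\le\|F_1\|_{4/3}\|F_2\|_{4/3}$ if $U_1,U_2$ are discs of radius $13$ with centers at distance at least $R_0$.

(ii) Let $F_i$ be local to $\D_6(z_i)$, and $2\le j\le q\le p$. The joint cumulant of $F_1,\dots,F_j$ is
\[
\lesssim\prod_i\|F_i\|_q\ \sum_{T}\prod_{\{i,i'\}\in T}(1+|z_i-z_{i'}|)^{-2}
\]
in modulus, where the sum runs over the trees on $\{1,\dots,j\}$.

(iii) Let $\xi,\xi'$ be covariant vector fields whose values at $0$ are local to $\D_6$. Their cross spectral density is
\[
g^\perp(\xi,\xi')P_\perp(k)+g^\parallel(\xi,\xi')P_\parallel(k)
\]
up to an error $\lesssim|k|\,\|\xi(0)\|_2\|\xi'(0)\|_2$. Here $g^\perp,g^\parallel$ are non-negative symmetric bilinear forms, bounded in these norms. There is a linear form $\mu$, unchanged by mollification, with $\mu(\chi*\omega_\perp)=1$, $\mu(\chi*\omega_\parallel)=0$ and
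\[
\mu(\xi)^2\le g^\perp(\xi,\xi)\le\mu(\xi)^2+g^\parallel(\xi,\xi).
\]
\end{lemma}

Suppose that $F(z)$ is centered, local to $\D_6(z)$, and zero for $z$ outside a disc of radius $N\ge2$. By (ii), the $j$-th cumulant of $\int F$ is $\lesssim N^2\ln^{j-1}N\sup_z\|F(z)\|_q^j$. Expressing moments by cumulants, we obtain for even $q\le p$
\begin{equation}\label{rosenthal}
\Big\|\int F\Big\|_2^2\lesssim\ln N\int\|F(z)\|_2^2\,dz,\qquad
\Big\|\int F\Big\|_q\lesssim\Big\|\int F\Big\|_2+N^{\frac23}\ln N\,\sup_z\|F(z)\|_q .
\end{equation}

\subsection{Norms and couplings}

Let $G=-\frac1{2\pi}\ln|x|$, $\chi_L=L^{-2}\chi(\cdot/L)$ and $G_L=G-\chi_L*G$. We identify kernels with convolution operators. By Newton's theorem $G_L$ is supported in $\D_{L/2}$, and
\begin{equation}\label{newton}
u=\chi_Lu+G_L(-\Delta u).
\end{equation}
For a distribution $f$ and an open set $V$ let
\[
[f]_V:=\inf\{\textstyle\sup_V|w|\ :\ w\text{ continuous},\ -\Delta w=f\text{ in }V\}.
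\]
Thus $[\Delta u]_V$ is the distance of $u$ to the harmonic functions on $V$. On scale $L$ we write $[f]_y$ for $V=\D_L(y)$, and ``lattice point'' means a point of $L\mathbb Z^2$. We usually choose units in which $L=1$, and mark norms on the next scale $\ell$ by a prime.

For $\varphi\in C_c^\infty(\D_1(y))$, the identity $\varphi\Delta w=\Delta(\varphi w)-2\nabla\cdot(w\nabla\varphi)+w\Delta\varphi$ gives
\[
|\langle f,\varphi\rangle|\lesssim[f]_y\|\varphi\|_{C^2},\qquad
|G*(\varphi f)(x)|\lesssim[f]_y\|\varphi\|_{C^2}\ln(2+|x-y|).
\]
With a partition of unity we deduce, for $\operatorname{diam}V\le N$ and $N\ge2$,
\begin{equation}\label{patch}
[f]_V\lesssim\ln N\sum_{y\in\mathbb Z^2,\ \operatorname{dist}(y,V)<1}[f]_y .
\end{equation}
In particular, suprema of $[f]_y$ over real $y$ are controlled by maxima over lattice points.

A covariant random linear map $A$ from continuous functions to distributions is \emph{admissible on scale $L$} if $A1=0$, and if the restriction of $Au$ to $\D_L(y)$ depends only on the restrictions of $u,\omega_\perp,\omega_\parallel$ to $\D_{6L}(y)$. We set
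\[
|A|_y:=\sup_{|u|\le1}[Au]_y,\qquad\|A\|_q:=\big\||A|_0\big\|_q,\qquad\widetilde A:=A-\E A .
\]
Then $[Au]_y\le|A|_y\osc_{\D_{6L}(y)}u$. The mean $\E A$ is the convolution with a compactly supported radial distribution of zero mass. In particular it annihilates the coordinate functions $x$. We define the constant
\[
c(A):=\tfrac14(\E A)|x|^2 .
\]
Note that $c(\Delta)=1$, $c(A\chi_L)=c(A)$ and $|c(A)|\lesssim\|A\|_1$.

The \emph{effective drift} of $A$ is the vector field $\xi=\chi_L*(Ax)$. Applying Lemma \ref{L:gauss}(iii) to effective drifts defines $g^\bullet(A,A')$, for $\bullet\in\{\perp,\parallel\}$, and $\mu(A)$. These numbers do not depend on $L$, and $|g^\bullet(A,A')|\lesssim\|A\|_2\|A'\|_2$ by scale invariance of $\omega_\perp,\omega_\parallel$. We abbreviate $g^\bullet(A)=g^\bullet(A,A)$ and $g=g^\perp+g^\parallel$.

Let $L=1$ and let $A$ be centered. Inserting $1=\int\chi(\cdot-z)\,dz$ and expanding the smooth functions $v,\varphi$ around $z$, we find
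\begin{equation}\label{multipole}
\langle Av,\varphi\rangle=\int\varphi\,\xi\cdot\nabla v+\int R,\qquad
|R(z)|\lesssim|A|_z\big(|\varphi||\nabla^2v|+(|\nabla\varphi|+|\nabla^2\varphi|)|\nabla v|\big).
\end{equation}
Here $R(z)$ is centered and local to $\D_6(z)$, and each derivative on the right stands for its supremum over $\D_6(z)$.

Denote by $A^*1$ the functional $u\mapsto\langle Au,1\rangle$ on compactly supported $u$. Take $\varphi=1$ and $v=v_0(\cdot/N)$ in \eqref{multipole}. By \eqref{rosenthal}, the variance of $\langle Av,1\rangle$ tends to $g^\parallel(A)\int|\nabla v_0|^2$ as $N\uparrow\infty$. Since $(\E A)^*1=0$, for all admissible operators
\begin{equation}\label{ward}
g^\parallel(A,A')\ \text{ depends only on }A^*1\text{ and }A'^*1 .
\end{equation}

\subsection{The effect of averaging}

\begin{lemma}\label{L:linear}
Let $A$ be admissible on scale $1$ with $c(A)=0$. Then
\[
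|(\E A)\chi_\ell|'\lesssim\ell^{-2}|\E A|,\qquad
\|A\chi_\ell\|_p'\le C_\ell\sqrt{g(A)}+\ell^{-\frac14}\|A\|_p .
\]
If $f$ is a centered covariant distribution whose restriction to $\D_1$ is local to $\D_6$, then $\|[f]_0'\|_{p/8}\le\ell^{\frac32}\|[f]_0\|_{p/8}$.
\end{lemma}

\begin{proof}
\step{1}{The mean} Let $M=\E A$. By \eqref{newton}, $Mv=\chi_1Mv-G_1M\Delta v$, so $|Mv(x)|\lesssim|M|\,\|v\|_{C^2(\D_9(x))}$. By symmetry and $c(A)=0$, $M$ annihilates cubic polynomials. Subtracting a Taylor polynomial gives $|M\chi_\ell u|\lesssim\ell^{-4}|M|\sup|u|$, and the first claim follows.

\step{2}{Reduction to smooth kernels} From $f=-\Delta G_\ell f+\chi_\ell f$ we obtain
\[
[f]_0'\lesssim\max_{|y|\le2\ell}[f]_y+\sum_{\Phi}\sup_{\D_\ell}|\Phi*f|,\qquad
\Phi\in\{G_\ell-G_1,\ \ell^2\chi_\ell\}.
\]
Both kernels are supported in $\D_\ell$, with $|\Phi|\lesssim\ln\ell$ and $|\nabla^j\Phi|\lesssim(1+|x|)^{-j}$ for $1\le j\le3$. Hence $\nabla\Phi$ may be treated like $\Phi$. By Morrey's inequality on unit discs, the supremum over $\D_\ell$ costs a factor $\ell^{2/q}$ in $L^q(\PP)$. For $f$ as in the last claim, \eqref{rosenthal} gives $\|\Phi*f(x)\|_q\lesssim\ell\ln^2\ell\,\|[f]_0\|_q$ with $q=p/8$. This proves that claim.

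\step{3}{The fluctuation} Let $f=\widetilde A\chi_\ell u$ with $|u|\le1$. Then $[f]_y\lesssim\ell^{-1}|\widetilde A|_y$, and
\[
|\Phi*f(x)|\le\int_{\D_{3\ell}}|S(x,x')|\,dx',\qquad
S=\langle\widetilde A\chi_\ell(\cdot-x'),\Phi(x-\cdot)\rangle .
\]
By \eqref{multipole}, $S=\int h\cdot\xi+\int R$ with $h=\Phi(x-\cdot)\nabla\chi_\ell(\cdot-x')$ and
\[
\sup|h|+\ell^{-1}\|h\|_{L^2}+\|\nabla h\|_{L^2}\lesssim\ell^{-3}\ln\ell,\qquad
\|R(z)\|_p\lesssim\frac{\ell^{-3}\ln\ell}{1+|x-z|}\|A\|_p .
\]
By Lemma \ref{L:gauss}(iii), the variance of $\int h\cdot\xi$ is $\lesssim g(A)\|h\|_{L^2}^2+\|A\|_2^2\|h\|_{L^2}\|\nabla h\|_{L^2}$. So \eqref{rosenthal} yields
\[
\|S\|_p\lesssim\ell^{-2}\ln^2\ell\,\big(\sqrt{g(A)}+\ell^{-\frac13}\|A\|_p\big).
\]
Integrate over $x'$, use Step 2, and note that $\frac2p-\frac13<-\frac14$.
\end{proof}

\subsection{Comparison with a Gaussian drift}

Given centered admissible operators $A_i$, their \emph{surrogates} are $A_i^\circ=\xi_i^\circ\cdot\nabla$. Here the $\xi_i^\circ$ are jointly Gaussian, with cross spectral densities exactly $g^\perp(A_i,A_j)P_\perp+g^\parallel(A_i,A_j)P_\parallel$. They can be realized as linear combinations of independent copies of $\omega_\perp,\omega_\parallel$. Let $a_0=10^{-4}$. We call a radial kernel $\Gamma$ \emph{$\Lambda$-smooth} if it is supported in $\D_{\Lambda^{1+a_0}}$ and $\int|\hat\Gamma(q)|(1+\Lambda|q|)^6dq\le\Lambda^{a_0}$.

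\begin{lemma}\label{L:compare}
Let the $A_i$ be centered and admissible on scale $1$, and let $\Lambda$ be large. Let $Y,Y'$ be of the form $A_i$, $A_i\Gamma A_j$ or $A_i\Gamma A_j\Gamma'A_k$ with $\Lambda$-smooth kernels. Replacing all $A_i$ by their surrogates changes $g^\bullet(Y,Y')$ and $c(Y)$ by $\lesssim\Lambda^{-a_0}\prod\|A_i\|_6$, the product running over the factors that occur.
\end{lemma}

\begin{proof}
Normalize $\|A_i\|_6=1$. Consider at most six statistics $\langle A_iv_i(\cdot/N),\varphi_i(\cdot/N)\rangle$, where $v_i,\varphi_i$ are bounded in $C^3$ and the $\varphi_i$ are supported in a fixed disc. By \eqref{multipole}, \eqref{rosenthal} and Lemma \ref{L:gauss}(iii), their covariances differ from those of the surrogates by $\lesssim N^{-1}\ln N$. By Lemma \ref{L:gauss}(ii), their cumulants of order $j\ge3$ are $\lesssim N^{2-j}\ln^{j-1}N$. So their joint moments are bounded, and are within $\lesssim N^{-1/2}$ of the Gaussian ones.

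Let $N\ge\Lambda':=\Lambda^{1+a_0}$, and write each kernel as $\Gamma(x-y)=(2\pi)^{-2}\int\hat\Gamma(q)e^{iq\cdot x}e^{-iq\cdot y}dq$. After inserting cut-offs on scale $N$, the quantity $N^{-1}\langle Yx,\varphi(\cdot/N)\rangle$ becomes an integral of products of such statistics. Each kernel costs a factor $\Lambda^{a_0}(N/\Lambda)^6$. Hence the first two joint moments of these quantities for $Y$ and $Y'$ are $\lesssim\Lambda^{4a_0}(N/\Lambda)^{24}$, and are within $N^{-1/2}$ times this bound of the Gaussian ones. The same argument with $|x|^2/N^2$ in place of $x/N$, and $N=\Lambda'$, proves the claim on $c(Y)$.

The effective drifts of $Y,Y'$ are local on scale $\Lambda'$. The choice $N=\Lambda'$ shows that, in units of $\Lambda'$, the product of their $L^2$ norms is $\lesssim\Lambda^{28a_0}$. Now take $N=\Lambda^{1.01}$, and test with a divergence-free or a gradient vector field. By Lemma \ref{L:gauss}(iii), the normalized covariance equals $g^\perp(Y,Y')$ or $g^\parallel(Y,Y')$ up to $\lesssim\Lambda^{28a_0}\Lambda'/N$. The same holds for the surrogates. All errors are $\lesssim\Lambda^{-a_0}$.
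\end{proof}

\begin{lemma}\label{L:wick}
Let $A^\circ=\xi^\circ\cdot\nabla$, where $\xi^\circ$ is Gaussian with spectral density $S=g^\perp P_\perp+g^\parallel P_\parallel$. For smooth, compactly supported radial $\Gamma,\Gamma'$ and $I=\int\nabla\Gamma\cdot\nabla\Gamma'$,
\begin{gather*}
c(A^\circ\Gamma A^\circ)=\tfrac12(g^\perp-g^\parallel)\Gamma(0),\qquad
g^\bullet(A^\circ\Gamma A^\circ,A^\circ\Gamma'A^\circ)=\tfrac12g^\parallel g^\perp I,\\
g^\bullet(A^\circ,A^\circ\Gamma A^\circ\Gamma'A^\circ)=-\tfrac12g^\parallel g^\bullet I .
\end{gather*}
\end{lemma}

\begin{proof}
Write $\int_q$ for $(2\pi)^{-2}\int dq$. The symbol of $\E A^\circ\Gamma A^\circ$ is $-\int_q(k+q)\cdot S(q)k\,\hat\Gamma(k+q)$. Split $S=g^\parallel\id+(g^\perp-g^\parallel)P_\perp$. The first part contributes nothing because $\hat\Gamma$ is even. The second contributes $-\frac12(g^\perp-g^\parallel)\Gamma(0)|k|^2+o(|k|^2)$.

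By Wick's formula, the cross spectral density of $\xi^\circ\cdot\nabla\Gamma\xi^\circ$ and $\xi^\circ\cdot\nabla\Gamma'\xi^\circ$ tends, as $k\to0$, to
\[
\int_q\hat\Gamma\hat\Gamma'\big((q\cdot Sq)S-Sq\otimes Sq\big)
=g^\parallel g^\perp\int_q|q|^2\hat\Gamma\hat\Gamma'P_\perp=\tfrac12g^\parallel g^\perp I\,\id .
\]

For the last identity we need the first chaos of $A^\circ\Gamma A^\circ\Gamma'A^\circ x$. Contracting two neighboring factors produces a radial convolution of zero mass. It either annihilates $x$ or has a symbol vanishing at $k=0$. Contracting the outer factors produces a multiplier acting on $\xi^\circ$, which at $k=0$ equals $-\int_q\hat\Gamma\hat\Gamma'\,Sq\otimes q=-\frac12g^\parallel I\,\id$.
\end{proof}

\section{Scale-by-scale homogenization}

\subsection{The recursion}

Besides $B_n$ and $\rho_n$ we construct an operator $J_n$ that carries the compressible part of $B_n$. Both operators are admissible on scale $L_n$, the distribution $\rho_n$ is covariant and local in the same sense, \eqref{eff} holds, and
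\begin{equation}\label{invariants}
c(B_n)=0,\qquad J_n^*1=B_n^*1,\qquad\E J_n=0,\qquad\mu(J_n)=0 .
\end{equation}
We start from $B_0=b\cdot\nabla$, $\rho_0=1$ and $J_0=\sqrt{2\pi}\,\delta(\chi*\omega_\parallel)\cdot\nabla$. Writing $b\cdot\nabla u=\nabla\cdot(bu)-u\nabla\cdot b$ shows that $\|B_0\|_{2p}\lesssim\eps$ and $\|J_0\|_{2p}\lesssim\delta$.

Given $(B,\rho,J)=(B_n,\rho_n,J_n)$, take $L_n=1$. Let $H_zu$ be the $\LL$-harmonic function in $\D_{4\ell}(z)$ with the boundary values of $u$, and let $w_z$ be the expected exit time from this disc. Set
\[
\U^0:=\chi_\ell+G_\ell B\chi_\ell+G_\ell BG_\ell B,\qquad
\sigma^0:=G_\ell\rho+G_\ell BG_\ell\rho .
\]
If $-\LL u=s$ in $\D_{4\ell}(z)$, then $u=H_zu+sw_z$. Inserting \eqref{eff} twice into \eqref{newton}, we also have $u=\U^0u+s\sigma^0$ in $\D_\ell(z)$.

Call $z\in\mathbb R^2$ \emph{good} if $|B|_y\le\theta$ for all $y\in\D_{3\ell}(z)$, and \emph{bad} otherwise. Define
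\[
(\U,\sigma):=\int dz\,\chi_\ell(\cdot-z)\Big(1_{z\text{ good}}\,(\U^0,\sigma^0)+1_{z\text{ bad}}\,(H_z,w_z)\Big).
\]
Then $\U1=1$, and solutions satisfy $u=\U u+s\sigma$. With $c_n:=c(B\U)$ we set
\begin{gather}
B_{n+1}:=\frac{B\U-c_n\Delta}{1+c_n},\qquad\rho_{n+1}:=\frac{\rho+B\sigma}{1+c_n},\label{recursion}\\
J_{n+1}:=\frac{J\U-\E J\U-\mu(J\U)\,(\chi_\ell*\omega_\perp)\cdot\nabla}{1+c_n}.\nonumber
\end{gather}
We shall see that $c_n$ is small. On $\D_\ell$ these objects involve only the data in $\D_{6\ell}$, and \eqref{eff} holds for $n+1$. All subtracted operators have adjoints that annihilate constants. So \eqref{invariants} is preserved as well.

We write $g_n^\bullet:=g^\bullet(B_n)$. Then $g_0^\perp=2\pi\eps^2$ and $g_0^\parallel=2\pi\delta^2$. By \eqref{ward}, \eqref{invariants} and Lemma \ref{L:gauss}(iii),
\begin{equation}\label{gJ}
g^\perp(J_n)\le g^\parallel(J_n)=g_n^\parallel .
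\end{equation}

\subsection{Exceptional regions}

The next lemma says that $\U$ smooths at a point $y$ no matter how large $B$ is near $y$.

\begin{lemma}\label{L:osc}
There is a universal $\alpha\in(0,1)$ with the following property. For a lattice point $y$, let $Z(y)$ be the maximum of $|B|_{y'}$ over the lattice points with $10\le|y'-y|\le2\ell$. If $|u|\le1$, then $|\U u|\le2$ and
\[
\osc_{\D_6(y)}\U u\lesssim\ell^{-\alpha}+\min\{1,C_\ell Z(y)\}.
\]
\end{lemma}

\begin{proof}
For good $z$ we have $|\U^0u-\chi_\ell u|\le C_\ell\theta\le\ell^{-1}$ on $\D_\ell(z)$, by the choice of $\theta$. For bad $z$ we have $|H_zu|\le1$. The weight $\chi_\ell(\cdot-z)$ varies on scale $\ell$. It thus suffices to bound the oscillation of a solution $v$ of $\LL v=0$ in $\D_{3\ell}(y)$ with $|v|\le1$.

By \eqref{eff} and \eqref{patch}, $v$ is within $C_\ell Z(y)$ of a harmonic function $h$ on $\{11<|x-y|<2\ell-1\}$. Let $22<r<\ell/2$. By the classical Harnack inequality, the oscillation of $h$ on $\partial\D_r(y)$ is at most $2^{-\alpha}$ times its oscillation on $\{r/2<|x-y|<2r\}$, with a universal $\alpha$. By the maximum principle for $\LL$,
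\[
\osc_{\D_r(y)}v=\osc_{\partial\D_r(y)}v\le2^{-\alpha}\osc_{\D_{2r}(y)}v+C_\ell Z(y).
\]
Iterate over dyadic radii.
\end{proof}

Since the ensemble has long-range correlations, we must use H\"older's inequality, and cannot afford to lose integrability on every scale. The remedy is to gain integrability on everything except the largest contribution, and to follow the latter through all scales at once.

For a stationary field $X(y)\ge0$, with $X(y)$ local to $\D_{13}(y)$, let $X_{(2)}$ be the maximum of $\min\{X(y),X(y')\}$ over the lattice points $y,y'\in\D_{2\ell}$ with $|y-y'|\ge R_0$. Then $X\le X_{(2)}$ at all but $\lesssim1$ of these lattice points. Applying Lemma \ref{L:gauss}(i) to $X(y)^{3p/4}X(y')^{3p/4}$ gives the gain
\begin{equation}\label{second}
\|X_{(2)}\|_{3p/2}\lesssim\ell^{\frac4p}\|X\|_p .
\end{equation}
Define $\bar p>p$ by $1/\bar p=1/p-1/(300p)$.

\begin{lemma}\label{L:spine}
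There is a universal multiple $p_1\ge8p$ of $p$ with the following property. Let $X_n,Y_n,\Theta_n\ge0$ be stationary fields with $Y_0=X_0$ and
\[
X_{n+1}(0)\le Y_{n+1}(0)+\max_{y\in L_n\mathbb Z^2\cap\D_{2L_{n+1}}}\Theta_n(y)X_n(y).
\]
Suppose that $\Theta_n(y)$ is local to $\{4L_n<|x-y|<50L_{n+1}\}$ and that $\|\Theta_n\|_{p_1}\le\ell^{-\alpha/2}$. Then
\[
\|X_n\|_p\le\sum_{k\le n}2^{k-n}\|Y_k\|_{\bar p}.
\]
\end{lemma}

\begin{proof}
Iterating, $X_n(0)\le\sum_k\max Y_k(y_k)\prod_{j=k}^{n-1}\Theta_j(y_j)$. The maximum runs over at most $(20\ell^2)^{n-k}$ chains with $y_n=0$ and $|y_j-y_{j+1}|\le2L_{j+1}$. Along a chain $|y_j-y_k|\le3L_j$, so $\Theta_j(y_j)$ is local to $\{L_j<|x-y_k|<51L_{j+1}\}$. The enlargements of these annuli overlap at most three times. By Lemma \ref{L:gauss}(i), the product has $L^{300p}$ norm at most $\ell^{-\alpha(n-k)/2}$. Now use H\"older's inequality, a union bound over the chains, and $(20\ell^2)^{1/p}\ell^{-\alpha/2}\le\frac12$.
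\end{proof}

\subsection{The couplings control the norms}

We argue under the hypothesis
\begin{equation}\tag{$H_n$}
g_k^\parallel\le2\kappa^2g_k^\perp\quad\text{and}\quad g_k^\perp\le4\pi\kappa^2\eps^2\qquad\text{for all }k\le n,
\end{equation}
which will be verified in Proposition \ref{P:ode}.

\begin{proposition}\label{P:norms}
Under $(H_n)$ we have, for $k\le n+1$,
\begin{equation}\label{norms}
\|B_k\|_p^2+|\E B_k|\le Cg_k^\perp,\qquad\|J_k\|_p^2\le Cg_k^\parallel .
\end{equation}
For $k\le n$ we have $|c_k|\le Cg_k^\perp$ and $g_{k+1}^\bullet=g_k^\bullet\big(1+O((g_k^\perp)^{1/2})\big)$, and
\begin{equation}\label{onestep}
\|B_{k+1}-B_k\chi_{L_{k+1}}\|_{p/2}\le Cg_k^\perp,\qquad
\|J_{k+1}-J_k\chi_{L_{k+1}}\|_{p/2}\le C(g_k^\perp g_k^\parallel)^{\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $k$, with the hypothesis $\|B_j\|_p^2\le C_*g_j^\perp$ and $\|J_j\|_p^2\le C_*g_j^\parallel$ for $j\le k$. The constant $C_*$ is fixed at the end, and $\eps_0$ is chosen after $C_*$. Take $L_k=1$, drop the index $k$, and let $\beta=\|B\|_p$.

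\step{1}{Expansion} Let $Z=\sup_{\D_{5\ell}}|B|$. On $\{Z\le\theta\}$ we have $\U=\U^0$ on $\D_{\ell+7}$, and $\U$ is always bounded by $2$. As operators into the bounded functions on $\D_{\ell+7}$, therefore,
\begin{equation}\label{Uexp}
\U=\chi_\ell+O(Z),\qquad\U=\U^0+O(Z^3).
\end{equation}
By \eqref{invariants}, $c_k=O(\beta^2)$, while $\E J\U$ and $\mu(J\U)$ are $O(\beta\|J\|_p)$. This gives \eqref{onestep}. The slow variation of $g_k^\bullet$ follows from \eqref{onestep} and \eqref{gJ}, because $\sqrt{g^\bullet}$ is a seminorm and $g^\bullet(A\chi_\ell)=g^\bullet(A)$. Lemma \ref{L:linear} gives $|\E B_{k+1}|\le\frac12|\E B_k|+C\beta^2$, from which the bound on the mean follows.

\step{2}{Transport by $\U$} Let $A$ be $B$ or $J$. Let $\Theta(y)$ be a large multiple of $\ln\ell\,(\ell^{-\alpha}+\min\{1,C_\ell Z(y)\})$. It satisfies the assumptions of Lemma \ref{L:spine} once $\beta$ is small. Put
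\[
Y:=\Big(|A\U|_0'-\max_{|y|<2\ell}\tfrac12\Theta(y)|A|_y\Big)_+ .
\]
By \eqref{patch} and Lemma \ref{L:osc}, $Y\lesssim\ell^3|A|_{(2)}$. On $\{Z\le\theta\}$ we also have $|A\U|_0'\le|A\chi_\ell|_0'+C_\ell\theta\max_y|A|_y$. Since $C_\ell\theta\le\ell^{-1}$, this gives $Y\le|A\chi_\ell|_0'$ there. Hence, with $t=\frac1{100}$,
\[
Y\lesssim\big(|A\chi_\ell|_0'\big)^{1-t}\big(\ell^3|A|_{(2)}\big)^t+1_{Z>\theta}\,\ell^3|A|_{(2)} .
\]
Note that $\frac1{\bar p}=\frac{1-t}p+\frac{2t}{3p}$, and that $\PP(Z>\theta)\le C\beta^p$ is small. H\"older's inequality, \eqref{second}, Lemma \ref{L:linear} and Young's inequality yield
\[
\|Y\|_{\bar p}\le C_\ell\sqrt{g(A)}+\ell^{-\frac16}\|A\|_p .
\]
By Step 1, the terms subtracted in \eqref{recursion} have $L^{\bar p}$ norm $O(\beta\|A\|_p)$.

\step{3}{Conclusion} Lemma \ref{L:spine} now gives, for $A=B$ and for $A=J$,
\[
\|A_{k+1}\|_p\le2^{-k}\|A_0\|_{\bar p}+\sum_{j\le k}2^{j-k}\Big(C_\ell\sqrt{g(A_j)}+\ell^{-\frac18}\|A_j\|_p\Big).
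\]
We have $g(B_j)\le3\kappa^2g_j^\perp$ by $(H_n)$, and $g(J_j)\le2g_j^\parallel$ by \eqref{gJ}. Consecutive couplings have ratio close to one. Since $C_\ell$ does not depend on $C_*$, the induction closes for large $C_*$.
\end{proof}

\section{The flow of the couplings}\label{S:flow}

\subsection{One step}

For $m\le j$ let $\chi_{m,j}=\chi_{L_{m+1}}*\dots*\chi_{L_j}$, with $\chi_{j,j}$ the identity, and let $\Gamma_{m,j}=\chi_{m,j}*G_{L_{j+1}}$. In units of $L_m$, this kernel is $\ell^{j-m}$-smooth as soon as $j-m\ge C$. Odd Gaussian moments vanish. So Lemma \ref{L:compare} gives, for centered $A_i$ admissible on scale $L_m$,
\begin{equation}\label{cubic}
|g^\bullet(A_1,A_2\Gamma_{m,j}A_3)|\le C\ell^{-a_0(j-m)}\|A_1\|_6\|A_2\|_6\|A_3\|_6 .
\end{equation}
For bounded $j-m$ this is immediate from H\"older's inequality.

Such cubic terms could be larger than the quartic terms that drive the flow. We therefore absorb them into the couplings:
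\[
\hat g_n^\bullet:=g_n^\bullet+2\sum_{j\ge n}g^\bullet(\widetilde B_n,\widetilde B_n\Gamma_{n,j}\widetilde B_n).
\]
For $\bullet=\parallel$, \eqref{ward} allows us to replace the first factor of each argument by $J_n$. Thus \eqref{norms} and \eqref{cubic} give $\hat g_n^\bullet=g_n^\bullet(1+O((g_n^\perp)^{1/2}))$ for both values of $\bullet$.

\begin{proposition}\label{P:flow}
Assume $(H_n)$. With $\nu=\frac{\ln\ell}{4\pi}$ and $e_n=(g_n^\perp)^a+\ell^{-an}$,
\begin{align*}
c_n&=\nu(g_n^\perp-g_n^\parallel)+O(g_n^\perp e_n),\\
\ln(\hat g_{n+1}^\perp/\hat g_n^\perp)&=\nu(g_n^\parallel-2g_n^\perp)+O(g_n^\perp e_n),\\
\ln(\hat g_{n+1}^\parallel/\hat g_n^\parallel)&=-\nu g_n^\perp+O(g_n^\perp e_n).
\end{align*}
\end{proposition}

\begin{proof}
Write $\gamma=g_n^\perp$, $A=\widetilde B_n$ and $\Gamma_j=\Gamma_{n,j}$. Errors in operators are measured in $\|\cdot\|_6$. We treat $c_n$ and $\bullet=\perp$ first.

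\step{1}{Expansion to fourth order} Let $M$ be a radial convolution of zero mass. Then $Mx=0$, and its symbol vanishes at the origin. So a product that begins or ends with $M$ does not contribute to $g^\bullet$. This applies to $\E B_n=O(\gamma)$ and to $\E A\Gamma_nA$. By \eqref{recursion} and \eqref{Uexp}, we obtain $c_n=c(A\Gamma_nA)+O(\gamma^{3/2})$ and
\begin{multline*}
(1+c_n)^2g_{n+1}^\bullet=g_n^\bullet+2g^\bullet(A,A\Gamma_nA)\\
+g^\bullet(A\Gamma_nA,A\Gamma_nA)+2g^\bullet(A,A\Gamma_nA\Gamma_nA)+O(\gamma^{\frac52}).
\end{multline*}
Likewise
\[
\widetilde B_{n+1}=(A+A\Gamma_nA-\E A\Gamma_nA)\chi_{L_{n+1}}+O(\gamma^{\frac32}).
\]
Insert this into the sum defining $\hat g_{n+1}^\bullet$. Use \eqref{cubic} on scale $L_{n+1}$, together with $\chi_{L_{n+1}}\Gamma_{n+1,j}=\Gamma_j$. The cubic terms add up to those in $\hat g_n^\bullet$, and we are left with
\begin{multline}\label{quartic}
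(1+c_n)^2\hat g_{n+1}^\bullet-\hat g_n^\bullet
=g^\bullet(A\Gamma_nA,A\Gamma_nA)+2g^\bullet(A,A\Gamma_nA\Gamma_nA)\\
+2\sum_{j>n}\Big(g^\bullet(A\Gamma_nA,A\Gamma_jA)+g^\bullet(A,A\Gamma_nA\Gamma_jA)+g^\bullet(A,A\Gamma_jA\Gamma_nA)\Big)+O(\gamma^{\frac52}).
\end{multline}
By \eqref{cubic}, the $j$-th summand is $O(\ell^{-a_0(j-n)}\gamma^2)$.

\step{2}{Passage to a finer scale} Let $k=\min\{n,\lfloor a_1\ln\frac1\gamma\rfloor\}$ with a small $a_1>0$, and let $m=n-k$. If $k$ is bounded, then $e_n$ is bounded below and \eqref{quartic} already gives the claim. So assume that $k$ is large. By Proposition \ref{P:norms}, $g_j^\bullet=g_n^\bullet(1+O(k\gamma^{1/2}))$ for $m\le j\le n$. Iterating \eqref{onestep} gives
\[
A=\widetilde B_m\chi_{m,n}+O(C^k\gamma).
\]
Choose $a_1$ so that all powers of $C^k$ that occur are at most $\gamma^{-1/4}$.

Truncate the sum in \eqref{quartic} at $j\le n+k'$, where $k'=\lfloor a_0k/2\rfloor$, and replace $A$ by $\widetilde B_m\chi_{m,n}$. The cost is $O(\gamma^2e_n)$. The kernels become $\Gamma_{m,j}$ with $n\le j\le n+k'$. These are $\ell^k$-smooth in units of $L_m$. By Lemmas \ref{L:compare} and \ref{L:wick},
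\begin{align}
c_n&=\tfrac12(g_n^\perp-g_n^\parallel)\Gamma_{m,n}(0)+O(\gamma e_n),\nonumber\\
(1+c_n)^2\hat g_{n+1}^\bullet-\hat g_n^\bullet&=g_n^\parallel\big(\tfrac12g_n^\perp-g_n^\bullet\big)I+O(g_n^\bullet\gamma e_n),\label{oneloop}
\end{align}
where $I=\int\nabla\Gamma_{m,n}\cdot\nabla\big(\Gamma_{m,n}+2\sum_{j=n+1}^{n+k'}\Gamma_{m,j}\big)$.

\step{3}{The integrals} With $f_j=\hat\chi_{m,j}$ we have $\hat\Gamma_{m,j}=(f_j-f_{j+1})/|q|^2$. Hence
\[
\Gamma_{m,n}(0)=\int_q\frac{f_n-f_{n+1}}{|q|^2},\qquad
I=\int_q\frac{f_n^2-f_{n+1}^2-2(f_n-f_{n+1})f_{n+k'+1}}{|q|^2}.
\]
The term with $f_{n+k'+1}$ is $O(\ell^{-2k'})$. Moreover $f_{n+1}(q)=f_n(\ell q)\hat\chi(L_{m+1}q)$, and dropping the last factor costs $O(\ell^{-2k})$. By Frullani's formula, both integrals equal $\frac{\ln\ell}{2\pi}+O(e_n)=2\nu+O(e_n)$.

\step{4}{The compressible coupling} For $\bullet=\parallel$ we need the error in \eqref{oneloop} to be proportional to $g_n^\parallel$. By \eqref{ward}, the first factor of each argument of $g^\parallel$ can be exchanged without error: $B_n$ and $A$ for $J_n$, and $B_{n+1}$ and $\widetilde B_{n+1}$ for $(J_n\U-\E J_n\U)/(1+c_n)$. Make this exchange before expanding $\U$ in Step 1. In Step 2, use in addition
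\[
J_n=J_m\chi_{m,n}+O\big(C^k(\gamma g_n^\parallel)^{\frac12}\big).
\]
Every error term then contains two factors $J$ in place of two factors $B$. By \eqref{norms} it gains the factor $g_n^\parallel/\gamma$.

The main terms are unchanged. Indeed $g^\parallel(\widetilde B_m-J_m)=0$, so the drifts of the two surrogates differ by a divergence-free field. Placed as a first factor, such a drift does not contribute to $g^\parallel$.

This proves \eqref{oneloop} for both values of $\bullet$. Divide by $\hat g_n^\bullet$ and insert the formula for $c_n$.
\end{proof}

\subsection{Integration of the flow}

Let $\bar\lambda_n=\prod_{k<n}(1+c_k)$.

\begin{proposition}\label{P:ode}
The hypothesis $(H_n)$ holds for all $n$. Moreover $g_n^\perp\le Cn^{-1/2}$ and $\sum_n(g_n^\perp)^{3/2}\le C\eps^a$. The sequence $\bar\lambda_n$ has a positive limit, and $\bar\lambda_n=\lambda(L_n)(1+O(\eps^a))$.
\end{proposition}

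\begin{proof}
Set
\[
m_n=\exp\Big(-\nu\sum_{k<n}g_k^\perp\Big),\qquad
y_n=\frac{\hat g_n^\perp}{\hat g_n^\parallel},\qquad
E_n=\eps+\sum_{k<n}g_k^\perp e_k .
\]
As long as $(H_{n-1})$ holds and $E_n$ is small, Proposition \ref{P:flow} shows that $\ln(\hat g_k^\parallel/m_k)$ and $\ln(\bar\lambda_ky_k)$ have increments $O(g_k^\perp e_k)$. It also gives $y_{k+1}-1=e^{-\nu g_k^\perp}(y_k-1)+O(y_kg_k^\perp e_k)$, that is,
\begin{equation}\label{ysum}
\frac{y_n}{m_n}=\frac1{m_n}+y_0-1+O\Big(\sum_{k<n}\frac{y_k}{m_k}g_k^\perp e_k\Big).
\end{equation}
The sequence $1/m_n+y_0-1$ is positive and increasing. By Gronwall's lemma it equals $y_n/m_n$ up to a factor $1+O(E_n)$. Hence, up to such factors,
\begin{equation}\label{solution}
g_n^\parallel\approx2\pi\delta^2m_n,\qquad
g_n^\perp\approx2\pi m_nD(m_n),\qquad
\bar\lambda_n\approx\frac{\eps^2}{D(m_n)},
\end{equation}
where $D(m)=\delta^2(1-m)+\eps^2m$. Since $\delta^2/\kappa^2\le D\le\kappa^2\eps^2$, this implies $(H_n)$ and $g_n^\perp\le C\eps^2m_n$. By the definition of $m_k$ we have $\sum_kg_k^\perp m_k^a\le C$. Therefore $E_{n+1}\le C\eps^a$, which closes the induction and proves the summability claim.

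From $D(m)\ge\eps^2m$ we get $m_{n+1}^{-2}-m_n^{-2}\ge\eps^2$. So $m_n\le(\eps^2n)^{-1/2}$ and $g_n^\perp\le Cn^{-1/2}$. For fixed $\delta$ the $y_k$ are bounded. Dominated convergence in \eqref{ysum} thus gives $y_n\to1$, and so $\bar\lambda_n$ has a positive limit.

Finally let $\Psi(m)=\int_m^1\frac{2\,dr}{r^2D(r)}$, so that $\Psi(m(L))=\ln L$. By \eqref{solution}, $\Psi(m_n)=(1+O(\eps^a))\ln L_n$. Since $D(m)\le\kappa^2D(r)$ for $m\le r$, we have $\Psi(m)\lesssim m|\Psi'(m)|$. Hence $m_n=m(L_n)(1+O(\eps^a))$. The last claim follows because $m|D'(m)|\lesssim D(m)$.
\end{proof}

\section{Harnack constants and exit times}

So far we have controlled the shape of solutions. We now control the clock $\rho_n$, which requires bounds on traps. We write $\gamma_n=g_n^\perp$.

\subsection{Moments of the Harnack constant}

Let $K_n(y)$ be the least constant such that $\sup_{\D_{L_n}(y)}u\le K_n(y)\inf_{\D_{L_n}(y)}u$ for all non-negative $\LL$-harmonic $u$ in $\D_{5L_n}(y)$. It is local to $\D_{6L_n}(y)$. Take $L_n=1$, and let
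\[
F_y(r,r'):=\prod_{y'\in\mathbb Z^2,\ r-1\le|y'-y|\le r'+1}K_n(y').
\]
By chaining, $F_y(r,r')$ bounds the ratio of supremum and infimum over $\{r\le|x-y|\le r'\}$ of any positive function that is $\LL$-harmonic within distance $6$ of this set. By Lemma \ref{L:gauss}(i) there is a universal $q_0$ such that, for finite $S\subset\mathbb Z^2$ and $t>0$,
\begin{equation}\label{Kprod}
\Big\|\prod_{y\in S}K_n(y)^t\Big\|_q\le\|K_n\|_{q_0qt}^{t|S|}.
\end{equation}

We use the following comparison twice. Suppose that a positive $\LL$-harmonic $u$ is within $e$ of a harmonic function $h$ on $V$. Suppose that the classical Harnack constant of $V'\Subset V$ is $K_0'$. Applying the Harnack inequality to $h+e\ge u$ gives
\begin{equation}\label{pertharnack}
\sup_{V'}u\le K_0'\big(\inf_{V'}u+2e\big).
\end{equation}

\begin{lemma}\label{L:harnack}
Let $p_2=4q_0p_1$. There is a universal $K_*$ such that, for all $n$,
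\[
\|K_n\|_{p_2}\le K_*+1,\qquad\PP(K_n>K_*)\le C\gamma_n^{p/4}.
\]
\end{lemma}

\begin{proof}
Chaining discs of radius $1/(1+\sup_{\D_5}|b|)$ gives $\ln K_0\lesssim1+\sup_{\D_5}|b|$. This proves the case $n=0$ for a suitable $K_*\ge10$.

Assume the claim for $n$, and let $u>0$ be $\LL$-harmonic in $\D_{5\ell}$. By the maximum principle, the ratio of its supremum and infimum over $\D_{3\ell}$ is at most $F_0(r,r)$ for every $r\in[3\ell,4\ell]$. Taking the geometric mean over $r$, this ratio is at most
\[
F_*:=\prod_{|y|\le4\ell+1}K_n(y)^{2/\ell}.
\]
Thanks to the small exponent, \eqref{Kprod} gives $\|F_*\|_{2p_2}\le C_\ell$.

Let $Z=\sup_{\D_{5\ell}}|B_n|$. By \eqref{eff} and \eqref{patch}, $u$ is within $C_\ell ZF_*\inf_{\D_\ell}u$ of a harmonic function on $\D_{2\ell}$. So \eqref{pertharnack} yields
\[
K_{n+1}\le\min\{F_*,\,9+C_\ell ZF_*\}.
\]
Since $\|ZF_*\|_{p/2}\le C\gamma_n^{1/2}$, the event $\{C_\ell ZF_*>1\}$ has probability at most $C\gamma_n^{p/4}$. Both claims follow, the first by Cauchy--Schwarz on this event.
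\end{proof}

\subsection{Homogenization in a good region}

Let $\lambda_n=1/\E\rho_n$; its positivity is part of the induction in Proposition \ref{P:clock}. On scale $n$ we now measure length in units of $L_n$ and time in units of $L_n^2/\lambda_n$. Then \eqref{eff} holds with $\rho=\lambda_n\rho_n$, which has mean one. In these units, let $T_n(y)$ be the expected time spent in $\D_1(y)$ before leaving $\D_{12}(y)$, maximized over the starting point.

\begin{lemma}\label{L:escape}
For $r\ge12$, the expected time spent in $\D_1(y)$ before leaving $\D_r(y)$ is at most $T_n(y)F_y(12,r)$. For $r=14\ell$ it is also at most $T_n(y)V(y)$, where $V(y)$ is local to $\{4<|x-y|<50\ell\}$ and $\|V(y)\|_{p_1}\lesssim\ln\ell$.
\end{lemma}

\begin{proof}
Let $v(x)$ be the probability of leaving a very large disc before hitting $\overline{\D_1(y)}$. Starting from $\partial\D_{12}(y)$, the process reaches $\partial\D_r(y)$ before $\overline{\D_1(y)}$ with probability at least $\inf_{\partial\D_{12}(y)}v/\sup_{\partial\D_r(y)}v$. Decomposing the path into excursions gives the first claim.

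For the second, let $F=F_y(12,29\ell)$, and let $Z$ be the maximum of $|B_n|_{y'}$ over the lattice points with $19\le|y'-y|\le28\ell+1$. On $\{20<|x-y|<28\ell\}$, the function $v$ is within $C_\ell ZF\inf v$ of a harmonic function. The classical Harnack constant of $\{40\le|x-y|\le14\ell\}$ in this annulus is $\lesssim\ln\ell$. This is because circle averages of a harmonic function are affine in the logarithm of the radius. By \eqref{pertharnack}, we may take for $V(y)$ a constant multiple of
\[
F_y(12,40)\min\{F,\ \ln\ell+C_\ell ZF\}.
\]
Its norm is bounded by means of \eqref{Kprod} and Lemma \ref{L:harnack}, since $C_\ell ZF>1$ has small probability.
\end{proof}

\begin{lemma}\label{L:hom}
Let $N$ exceed a universal constant. Suppose that all lattice points $y\in\D_{2N}$ satisfy
\begin{equation}\label{goodregion}
K_n(y)\le K_*,\qquad|B_n|_y+[\rho-1]_y\le N^{-4},\qquad T_n(y)\le\mathsf T .
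\end{equation}
Let $\tau$ be the exit time from $\D_N$. Let $P$ be a polynomial of degree at most two with $|\nabla P|\le N$ on $\D_{2N}$. Then, for $x\in\D_N$,
\[
\big|\qE_xP(X_\tau)-P(x)-\Delta P\,\qE_x\tau\big|\lesssim N+\mathsf T .
\]
In particular $\qE_x\tau\lesssim N^2+\mathsf T$.
\end{lemma}

\begin{proof}
Let $u(x)=\qE_xP(X_\tau)-\Delta P\,\qE_x\tau$, so that $-\LL u=s:=-\Delta P$. Let $M=\sup_{\D_N}|u-P|$. In $\D_{N-7}$ we have $-\Delta(u-P)=B_nu+s(\rho-1)$. By \eqref{patch} and the maximum principle for $\Delta$,
\[
M-\sup_{N-7\le|x|\le N}|u-P|\lesssim N^{-2}\ln N\,(M+N).
\]

For $x$ in this boundary layer, pick a lattice point $y$ with $|y|\ge N+12$ and $|y-x|\le21$. Let $v$ be the probability of hitting $\overline{\D_1(y)}$ before leaving $\D_{30}(y)$. From $x$, the process reaches $\partial\D_{12}(y)$, and so leaves $\D_N$, before it leaves $\D_{30}(y)$, with probability at least
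\[
v(x)\big/\sup_{\partial\D_{12}(y)}v\ge1/F_y(12,21)\ge\pi_0 ,
\]
where $\pi_0>0$ is universal. By Lemma \ref{L:escape}, the expected exit time from $\D_{30}(y)$ is $\lesssim\mathsf T$. Stopping at the first of the two exit times gives
\[
|u-P|(x)-(1-\pi_0)M\lesssim N+\mathsf T .
\]
For large $N$ we can absorb $M$. For the last claim take $P=|x|^2/4$.
\end{proof}

\subsection{The clock}

\begin{proposition}\label{P:clock}
For all $n$,
\[
\|T_n\|_p\lesssim1,\qquad\|[\rho-1]_0\|_{p/8}\le\gamma_n,\qquad
\lambda_{n+1}/\lambda_n=1+c_n+O(\gamma_n^{3/2}).
\]
\end{proposition}

\begin{proof}
For $n=0$ we have $\rho=1$, and a barrier gives $\ln T_0\lesssim1+\sup_{\D_{12}}|b|$. Assume the first two claims up to $n$.

\step{1}{The source} Let $Z=\sup_{\D_{5\ell}}|B_n|$. By Lemma \ref{L:escape}, $w_z\le w:=\sum_{|y|<7\ell}T_n(y)V(y)$ for $z\in\D_{2\ell}$, and $\|w\|_{p/2}\le C$. Split $\rho=1+(\rho-1)$ in the definition of $\sigma$. The constant part is annihilated by $B_n$ unless some $z$ is bad. The other part is only met by $B_n$ near good points, where $|B_n|\le\theta$. Hence
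\[
[B_n\sigma]_0'\le C_\ell\min\{Z,\theta\}\max_{|y|<5\ell}[\rho-1]_y+C_\ell1_{Z>\theta}Z(1+w).
\]
Since $1_{Z>\theta}Z\le CZ^4$, the last term is $O(\gamma_n^2)$ in $L^{p/8}$. In particular $\E B_n\sigma=O(\gamma_n^{3/2})$, and \eqref{recursion} gives the third claim. Passing to the units of scale $n+1$ divides $[\,\cdot\,]'$ by $\ell^2$. By Lemma \ref{L:linear}, the new norm of $\rho-1$ is at most $2(\ell^{-1/2}+C_\ell\theta)\gamma_n+C\gamma_n^2\le\gamma_{n+1}$.

\step{2}{The exit time} Let $\mathcal G$ be the event \eqref{goodregion} with $N=12\ell$ and $\mathsf T=\ell\|T_n\|_p$. By Markov's inequality, Proposition \ref{P:norms} and Lemma \ref{L:harnack}, $\PP(\mathcal G^c)\lesssim\ell^{2-p}$ for small $\eps_0$. On $\mathcal G$ we use Lemma \ref{L:hom}. Off $\mathcal G$ we use $\ell^2T_{n+1}(0)\le2\sum_{|y|<2\ell}T_n(y)V(y)$. Together,
\begin{align*}
T_{n+1}(0)&\lesssim Y+\max_{|y|<2\ell}\ell^{-2}V(y)T_n(y),\\
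Y&:=1+\ell^{-1}\|T_n\|_p+1_{\mathcal G^c}\,(T_n)_{(2)}\,\ell^{-2}\sum_{|y|<2\ell}V(y).
\end{align*}
Apply H\"older's inequality with exponents $8p$, $\frac{3p}2$ and $8p$, and use \eqref{second}. This gives $\|Y\|_{\bar p}\lesssim1+\ell^{-1/10}\|T_n\|_p$. Lemma \ref{L:spine}, with $\Theta_n$ a multiple of $\ell^{-2}V$, now closes the induction.
\end{proof}

\section{Proofs of the main results}

By Propositions \ref{P:ode} and \ref{P:clock}, $\lambda_n$ converges to a positive limit $\lambda_\infty$, and
\begin{equation}\label{lambda}
\lambda_n=\lambda(L_n)(1+O(\eps^a)).
\end{equation}
Since $\lambda(L)\to\eps^2/\delta^2$, the bound on $\lambda_\infty$ in Theorem \ref{thm1} follows after decreasing $a$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $L\le\eps^{-1/10}$. Outside an event of probability $O(\eps)$ we have $\sup_{\D_L}|b|\le\eps^{1/2}$. Then $\LL|x|^2=4+O(\eps^{2/5})$ in $\D_L$, and the claim follows by optional stopping.

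Otherwise, let $n$ be maximal with $N:=L/L_n\ge\eps^{-1/10}$. By Proposition \ref{P:norms}, Lemma \ref{L:harnack} and Proposition \ref{P:clock}, condition \eqref{goodregion} with $\mathsf T=N$ fails with probability at most $CN^2\big((N^4\eps)^{p/8}+N^{-p}\big)\le C\eps$. When it holds, Lemma \ref{L:hom} with $P=|x|^2/4$ gives $\qE_0\tau_L=\frac{L^2}{4\lambda_n}(1+O(N^{-1}))$. Conclude by \eqref{lambda} and $\lambda(L)/\lambda(L_n)=1+O(\eps^2\ln N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\step{1}{Good scales} Let $N=N_n=n^{1/32}$ and $\mathsf T=N$. Since $\gamma_n\le Cn^{-1/2}$, a given lattice point violates \eqref{goodregion} with probability at most $Cn^{-p/32}\le Cn^{-8}$. By the Borel--Cantelli lemma, almost surely for all large $n$, \eqref{goodregion} holds at all lattice points of scale $L_n$ in $\D_{n^3L_n}$. Fix such an environment.

\step{2}{The invariance principle} Given a large $L$, choose $n$ maximal with $N_n^{3/2}L_n\le L$, and use the units of scale $n$. Let $t_0=0$. Let $t_{j+1}$ be the first exit time after $t_j$ from the disc of radius $N$ about the lattice point nearest to $X_{t_j}$. Write $\zeta=X_{t_{j+1}}-X_{t_j}$ and $\tau=t_{j+1}-t_j$, so that $|\zeta|=N+O(1)$. Apply Lemma \ref{L:hom} to linear and quadratic polynomials. Conditionally on the past, and within the good region,
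\[
\qE\zeta=O(1),\qquad\qE\tau=\tfrac14N^2+O(N),\qquad
\qE\,\zeta\otimes\zeta=\tfrac12N^2\id+O(N).
\]
Moreover $\qE\tau^2=O(N^4)$, by the Markov property and the uniform bound on the mean exit time.

The scale $L$ is of order $N^{3/2}$ and corresponds to $O(N)$ steps. During these the process moves by at most $O(N^2)$, so it stays in the good region. The accumulated drift and the displacement within one step are both $O(N)=o(N^{3/2})$. By Doob's inequality, $t_j=jN^2/4+o(N^3)$ in probability, uniformly in $j=O(N)$. The martingale invariance principle \cite[Theorem 7.1.4]{EK} and $\lambda_n\to\lambda_\infty$ give the claimed convergence in law.

\step{3}{Second moments} Since $\ln L=O(n)$, Step 2 applies uniformly to all starting points in $\D_{L\ln^2L}$. So, from any such point, the time $\tau'$ needed to move by a distance $L$ satisfies $\qE e^{-\tau'/L^2}\le e^{-a'}$, with $a'>0$ independent of $L$. By the strong Markov property, $\sup_{t\le L^2}|X_t|\ge jL$ has probability at most $e^{1-a'j}$ for all integers $j<\ln^2L$. Almost surely $|b(x)|$ grows more slowly than $|x|^{1/2}$, so the fourth moment of this supremum is at most a power of $L$. Hence $|X_{L^2}|^2/L^2$ is uniformly integrable, and its expectation tends to $4\lambda_\infty$.
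\end{proof}

\appendix

\section{Proof of Lemma \ref{L:gauss}}\label{A}

Let $\mathcal H_U$ be the Gaussian Hilbert space generated by the restrictions of $\omega_\perp,\omega_\parallel$ to $U$. The two fields are independent, and their laws differ by a rotation of the values. It suffices to discuss $\omega_\perp$, for which $\E\langle\omega_\perp,f\rangle^2=\|P_\perp f\|_{L^2}^2$.

\step{1}{Geometry} Let $f$ be supported in a disc or annulus $U$, and write $P_\perp f=f-\nabla\phi$. Take cut-off functions $\eta_i$, one for each component of the complement of $U$. Each equals one on the corresponding component of the complement of $U^+$, and vanishes on $U$ and on the other component. Let $\phi_i$ be the average of $\phi$ over the corresponding collar in $U^+\setminus U$. Then
\[
\tilde f=P_\perp f+\nabla\sum_i\eta_i(\phi-\phi_i)
\]
is supported in the closure of $U^+$ and satisfies $P_\perp\tilde f=P_\perp f$. By Poincar\'e's inequality on the collars, $\|\tilde f\|_{L^2}\lesssim\|P_\perp f\|_{L^2}$. So every $h\in\mathcal H_U$ is represented by a test function on $U^+$ of norm $\lesssim\|h\|_2$. This has two consequences.

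(a) If the $U_i^+$ overlap at most $N$ times and $h_i\in\mathcal H_{U_i}$, then $\|\sum h_i\|_2^2\lesssim N\sum\|h_i\|_2^2$.

(b) For discs of radius $r$ with centers at distance $d\ge8r$, the maximal correlation between the two spaces is $\lesssim r^2/d^2$. This is because the kernel of $P_\perp$ decays like $|x|^{-2}$.

\step{2}{Proof of (i)} We use the following inequality \cite[Theorem 1]{CDP}. If the standard Gaussian vectors $X_i$ are jointly Gaussian with covariance matrix at most $q\,\id$, then $\E\prod F_i(X_i)\le\prod\|F_i(X_i)\|_q$ for $F_i\ge0$. It extends to infinite dimensions by martingale convergence. By (a) it applies with $q\lesssim N$. By (b) it applies to two distant discs with $q=\frac43$.

\step{3}{Proof of (ii)} By approximation we may assume that the $F_i$ are bounded. Let $R$ be large depending on $p$. Merging nearby discs repeatedly, we group the $\D_6(z_i)$ into clusters. These lie in discs of a common radius $r\lesssim1$ whose centers are at distances $d_{\beta\beta'}\ge Rr$. If there is one cluster, use H\"older's inequality.

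Otherwise, each moment that enters the cumulant has the form $\E\prod_\beta G_\beta$, where $G_\beta$ is a product of at most $q-1$ of the $F_i$ from the cluster $\beta$. Let $\Pi_n$ be the projection on the $n$-th Wiener chaos. Hypercontractivity \cite[Chapter 5]{Janson} gives
\[
\|\Pi_nG_\beta\|_2\le q^{n/2}\|G_\beta\|_{q/(q-1)}\le q^{n/2}\prod_i\|F_i\|_q ,
\]
the product running over the factors of $G_\beta$. The diagram formula \cite[Chapters 3 and 7]{Janson} expands the moment in multigraphs $(k_{\beta\beta'})$ on the clusters. A multigraph with degrees $n_\beta$ arises from $\prod n_\beta!/\prod k_{\beta\beta'}!$ pairings. The kernel of $\Pi_{n_\beta}G_\beta$ has norm $\|\Pi_{n_\beta}G_\beta\|_2/\sqrt{n_\beta!}$. Let $\varrho_{\beta\beta'}\lesssim r^2/d_{\beta\beta'}^2$ be the correlation from (b). By Cauchy--Schwarz and the multinomial bound $n_\beta!/\prod_{\beta'}k_{\beta\beta'}!\le q^{n_\beta}$, the multigraph contributes at most
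\[
\prod_{\beta<\beta'}(q^2\varrho_{\beta\beta'})^{k_{\beta\beta'}}\prod_i\|F_i\|_q .
\]
For large $R$ the series converges geometrically.

Multiply the covariance between the clusters $\beta$ and $\beta'$ by a parameter $s_{\beta\beta'}\in[0,1]$. The cumulant becomes a power series in these parameters. It vanishes whenever the graph of non-zero parameters is disconnected. So only connected multigraphs survive. Each contains a spanning tree, and (ii) follows.

\step{4}{Proof of (iii)} By Step 1,
\[
\Pi_1\xi^i(0)=\langle\omega_\perp,f_\perp^i\rangle+\langle\omega_\parallel,f_\parallel^i\rangle ,
\]
where the $f_\bullet^i$ are supported in $\overline{\D_{12}}$ and have $L^2$ norm $\lesssim\|\xi(0)\|_2$. The matrices $\int f_\bullet$ do not depend on the choice of representatives, since two choices differ by the gradient or the curl of a compactly supported function. By isotropy $\int f_\bullet=\mu_\bullet\,\id$. The first chaos therefore contributes $\mu_\perp\mu_\perp'P_\perp+\mu_\parallel\mu_\parallel'P_\parallel$ to the spectral density, up to the stated error.

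By (b), the higher chaoses have covariance $\lesssim(1+|z|)^{-4}\|\xi(0)\|_2\|\xi'(0)\|_2$. Their spectral density is thus Lipschitz. By isotropy it equals $w(\xi,\xi')\,\id$ at the origin, where $w$ is a non-negative symmetric form. The claim follows with $g^\bullet=w+\mu_\bullet\mu_\bullet'$ and $\mu=\mu_\perp$. The same proof applies to functionals of finitely many independent copies of the two fields, as needed for the surrogates.\qed

\end{document}
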